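\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Non-uniqueness for the MHD equations with velocity in every Ladyzhenskaya--Prodi--Serrin class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the three-dimensional viscous and resistive MHD equations, a Ladyzhenskaya--Prodi--Serrin condition on the velocity alone is known to imply smoothness at positive times. We prove that it does not imply uniqueness. Starting from a fluid at rest and a magnetic field that is small in $H^\beta$, $\beta<\frac12$, we construct a continuum of global Leray--Hopf solutions of the unforced equations. They satisfy the energy equality, and their velocities are arbitrarily small in all the Ladyzhenskaya--Prodi--Serrin spaces, from $L^2_tL^\infty_x$ to $L^\infty_tL^3_x$. The velocities are even continuous in a subcritical space $L^p$, $p>3$, down to the initial time. The proof uses a sequence of unstable magnetic columns. A corrector function shows that the energy dissipated on each column excites the next one.

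\medskip
\emph{Key words}: MHD equations; Non-uniqueness; Leray--Hopf solutions; Critical spaces; Velocity-only criteria.

\medskip
\emph{Mathematics Subject Classifications}: 35A02, 35Q35, 76E25, 76W05.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This article asks how far the velocity alone controls an electrically conducting fluid. We consider the incompressible magnetohydrodynamics (MHD) equations on $(0,\infty)\times\R^3$,
\begin{equation}\label{mhd}
\begin{cases}
\partial_tv-\nu\Delta v+(v\cdot\nabla)v+\nabla\Pi=(H\cdot\nabla)H,\\
\partial_tH-\Delta H+(v\cdot\nabla)H-(H\cdot\nabla)v=0,\\
\dv v=\dv H=0.
\end{cases}
\end{equation}
Here $v$ is the velocity, $H$ the magnetic field and $\Pi$ the total pressure. The resistivity has been scaled to one, and $\nu>0$ is arbitrary. A \emph{Leray--Hopf solution} is a weak solution in $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ which attains its data in $L^2$ and obeys
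\begin{equation}\label{energy}
\|(v,H)(t)\|_{L^2}^2+2\int_0^t\big(\nu\|\nabla v\|_{L^2}^2+\|\nabla H\|_{L^2}^2\big)\,ds\le\|(v,H)(0)\|_{L^2}^2 .
\end{equation}
Such solutions exist for all divergence-free $L^2$ data \cite{DL,ST}. For $H=0$, \eqref{mhd} is the Navier--Stokes system, with which we begin.

\subsection{Research progress on regularity and uniqueness}

A Leray--Hopf solution of the Navier--Stokes equations that satisfies the Ladyzhenskaya--Prodi--Serrin (LPS) condition
\begin{equation}\label{lps}
v\in L^q(0,T;L^p(\R^3)),\qquad \frac2q+\frac3p=1,\quad 3\le p\le\infty,
\end{equation}
is \emph{smooth} for $t>0$ and is \emph{unique}. The endpoint $p=3$ is due to Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. Tao \cite{Tao} made it quantitative with a triple exponential bound, and Liu and Meng \cite{LM} have reduced this to a double exponential.

Just outside \eqref{lps}, uniqueness fails. Following the program of Jia and \v Sver\'ak \cite{JS}, Albritton, Bru\'e and Colombo \cite{ABC} proved this with an external force. Without a force, Hou, Wang and Yang \cite{HWY} gave a computer-assisted proof; see also \cite{CIJP} and the references there. Hou, Qin, Song and Zhang \cite{HQSZ} gave an analytic proof, with solutions in $L^\infty_tL^{3,\infty}_x$. These results apply to \eqref{mhd} with $H=0$, but the velocities in them necessarily violate \eqref{lps}.

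For MHD, both conclusions persist if \eqref{lps} is imposed on the pair $(v,H)$; see \cite{Wu} and \cite[Appendix B]{LZZ}. Regularity at the endpoint was proved by Mahalov, Nicolaenko and Shilkin \cite{MNS} and quantified by Lai and Zhang \cite{LZ}. A central theme of the subject, reviewed in \cite{LZ}, is that conditions on $H$ are often superfluous. He and Xin \cite{HX} and Zhou \cite{Zhou} showed that \eqref{lps} with $p>3$, imposed on $v$ alone, gives smoothness; see also \cite{CMZ}. For regular data it therefore gives uniqueness too.

The natural question is whether the uniqueness half of the LPS theorem also has a velocity-only form in the energy class. The usual argument does not apply. The energy of the difference $(w,b)$ of two solutions is fed by the term $\int\curl H\cdot(b\times w)$, in which $v$ does not appear. The known non-uniqueness results for \eqref{mhd} do not decide the matter either. They use an external force \cite{XZ}, or solutions outside the Leray--Hopf class \cite{LZZ,Dai}.

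\subsection{Formulation of main results}

We show that the answer is negative for every exponent in \eqref{lps}.

\begin{thm}\label{main1}
Let $\nu>0$ and $0\le\beta<\frac12$. There is $\alpha>0$ with the following property. For every $\eta>0$ there are a divergence-free field $H_0$ with $\|H_0\|_{H^\beta}\le\eta$, and global Leray--Hopf solutions $(v_\vartheta,H_\vartheta)$, $\vartheta\in[\frac12,1]$, of \eqref{mhd} with the same data $(0,H_0)$, such that:
\begin{enumerate}
\item[(a)] the velocities $v_\vartheta$ are pairwise distinct;
\item[(b)] each solution is smooth for $t>0$, belongs to $C([0,\infty);L^2)$, and satisfies \eqref{energy} with equality;
\item[(c)] for all $t>0$ and $3\le p\le\infty$,
\begin{equation}\label{vbound}
\|v_\vartheta(t)\|_{L^p}\le\eta\,t^{-\frac12(1-\frac3p)}\min\{t,t^{-1}\}^{\alpha}.
\end{equation}
\end{enumerate}
In particular $\|v_\vartheta\|_{L^q(0,\infty;L^p)}\le\eta\alpha^{-1/2}$ for all $(p,q)$ in \eqref{lps}, and $v_\vartheta\in C([0,\infty);L^p)$ for some $p>3$.
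\end{thm}

The construction also shows that velocity-only bounds give no quantitative stability estimate, even for smooth solutions.

\begin{thm}\label{main2}
Let $\nu,\eta>0$. There are two sequences $U^m,\widetilde U^m$ of global smooth solutions of \eqref{mhd}, whose energies and whose velocity norms in all the spaces \eqref{lps} are at most $\eta$, such that $U^m(0)$ and $\widetilde U^m(0)$ have the same limit in $L^2$, while
\[
\inf_m\ \sup_{0\le t\le1}\|U^m(t)-\widetilde U^m(t)\|_{L^2}>0 .
\]
\end{thm}

\begin{remark}
The range of $\beta$ is sharp. Small data in $H^{1/2}$ generate a global strong solution, and weak--strong uniqueness applies to it. Our solutions are axisymmetric and swirl-free, with toroidal magnetic field. For smooth data this class is globally regular \cite{Lei}.
\end{remark}

\begin{remark}
We do not settle whether $v\in L^\infty_tL^3_x$ alone excludes singularities at \emph{positive} times, that is, whether $H$ can be removed from the hypotheses of \cite{MNS,LZ}. Nor do we obtain velocities that are bounded up to $t=0$.
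\end{remark}

\subsection{New ingredients of the proof}

The closest earlier work is \cite{HQSZ}, and our proof has the same architecture. A perturbation is amplified at one scale, and its quadratic stress seeds the next larger scale. In \cite{HQSZ} the amplifiers are Gaussian swirls, and the sign of the stress, including the second-order change of the background, is determined there. The loop of transient growth and quadratic feedback is familiar from transition theory \cite{TTRD}, and an inverse cascade underlies the non-uniqueness in \cite{CP}.

Here the amplifier must work while the fluid stays almost at rest. We use the exact solution
\[
v=0,\qquad H=Se^{-t}J_1(r)e_\theta ,
\]
where $J_1$ is the Bessel function. This column has an interchange instability of the kind studied by Tayler \cite{Tayler}. During its lifetime it amplifies perturbations by about $e^{\lambda S}$, for an absolute constant $\lambda>0$. Suppose that a perturbation peaks at size $\delta$ on one column. It gives a coaxial column, wider by a factor $M$, an input of size $M^{-3}\delta^2$. The process therefore sustains itself at the level
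\[
\delta\approx M^3e^{-\lambda S},
\]
which is exponentially \emph{small} if $M=e^{\gamma S}$ with $\gamma$ small. We let $S$ grow like the logarithm of the frequency. Then the magnetic field is supercritical and the velocity is subcritical. Three difficulties arise.

First, the columns must be cut off to have finite energy, and this creates a Lorentz force. We make them so long that this force is negligible compared with the input.

Second, since $\delta$ is exponentially small, all losses must be of size $e^{O(\ep S)}$ with $\ep\ll\gamma$. We obtain matching upper and lower bounds for the amplification from a weighted energy and an adjoint solution.

Third, the quadratic stress has no evident sign. Since $J_1(r)e_\theta$ is an eigenfunction of the Laplacian, the response of the column can be absorbed into an explicit corrector of the test function. The main part of the output then turns out to be the energy dissipated by the perturbation. This positive quantity serves as the variable in a one-parameter shooting argument.

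\subsection{Notations}
\begin{enumerate}
\item We write $x=(x_h,z)$ and $r=|x_h|$, with cylindrical frame $e_r,e_\theta,e_z$. We set $Df=\partial_rf+f/r$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.
\item $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^3)$. The Leray projection $\PP$ acts on each member of a pair of vector fields.
\item $\X$ is the space of $L^2$ pairs $W=(w,be_\theta)$, where $w=w^re_r+w^ze_z$ is divergence-free and $w^r,w^z,b$ depend only on $(r,z)$.
\item The \emph{axial spectrum} of a function is the support of its Fourier transform in $z$. The multiplier $P_K$ has symbol $\psi(k/K)$ in the axial frequency $k$. Here $\psi$ is smooth and even, $0\le\psi\le1$, $\psi=1$ on $[-\frac12,\frac12]$, and $\operatorname{supp}\psi\subset[-1,1]$.
\item Constants may depend on $\nu$. Dependence on the small parameter $\ep$ is shown by a subscript.
\end{enumerate}

\subsection{Plan of the paper}
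Section \ref{s2} introduces the columns and the approximate solution. In Section \ref{s3} we deduce both theorems from Proposition \ref{stage}, which describes the passage from one column to the next. That proposition is proved in Section \ref{s4}. The adjoint solution is constructed in Appendix \ref{app}.

\section{Preliminaries}\label{s2}

\subsection{The linearized operator and the Bessel column}

For $U=(v,H)$, write \eqref{mhd} as $\partial_tU=\LL U+\NN(U)$, where
\[
\LL U=(\nu\Delta v,\Delta H),\qquad
\NN(U)=\big(\PP\dv(H\otimes H-v\otimes v),\ \curl(v\times H)\big).
\]
Smooth solutions preserve $\X$, and they continue as long as they remain bounded. Given $h=h(r,z)$, put $a_h=2h/r$ and $c_h=\partial_rh-h/r$, so that $a_h+c_h=Dh$. The linearization of $\NN$ at $(0,he_\theta)$ and its adjoint on $\X$ are
\begin{equation}\label{B}
\begin{aligned}
\B_hW&=-\big(\PP(a_hb\,e_r),\ (c_hw^r+h_zw^z)e_\theta\big),\\
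\B_h^*\Psi&=-\big(\PP(\chi c_he_r+\chi h_ze_z),\ a_h\varphi^re_\theta\big),\qquad \Psi=(\varphi,\chi e_\theta).
\end{aligned}
\end{equation}
In Cartesian coordinates, each is $\PP$ composed with a matrix whose entries are linear in $h/r$ and $\nabla(he_\theta)$. We also have $\langle\NN(W),W\rangle=0$ and
\begin{equation}\label{tri}
\langle\NN(W),\Psi\rangle=\int(w\otimes w-b^2e_\theta\otimes e_\theta):\nabla\varphi+\frac br\,w\cdot\nabla(r\chi)\,dx .
\end{equation}
We set
\begin{equation}\label{sigma}
\sigma_\Psi=\frac{\varphi^r}r=\int_0^1s\,(\dv_h\varphi_h)(sx_h,z)\,ds .
\end{equation}
A similar formula holds for $\chi/r$, so both quotients are smooth if $\Psi$ is. On the axis, $\nabla\varphi=\sigma_\Psi\operatorname{diag}(1,1,-2)$.

Two Hardy inequalities will be used:
\begin{equation}\label{hardy}
\|w^r/r\|\le\|\partial_zw^z\|,\qquad \|\PP(fe_r)\|\le\|r\partial_zf\| .
\end{equation}
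The first follows from \eqref{sigma} and Minkowski's inequality. The second follows in the same way from $\PP(fe_r)=\PP(e_z\int_r^\infty\partial_zf\,dr')$.

For $h=J_1(r)$ the coefficients are $a=2J_1/r$ and $c=-J_2$, with $a(0)=1$. Define
\[
\lambda=\big(\max_r ac\big)^{1/2},\qquad C_0^2=\sup_r r^2|ac|<\infty,\qquad
\lambda_K=\big(\lambda^{-2}+(C_0K)^{-2}\big)^{-1/2},
\]
and $\lambda_\infty=\lambda$. Since $ac=r\partial_r(J_1/r)^2$ and $J_1$ has positive zeros, $\lambda>0$. Since $a+c=J_0$, we have $\lambda\le\frac12$.

\begin{lem}\label{weight}
For each $\ep>0$ there is a smooth $\mu(r)>0$, constant near $0$ and near $\infty$, such that $|a+\mu c|\le2(\lambda+\ep)\sqrt\mu$. Moreover, if $W\in\X$ has axial spectrum in $[-K,K]$, $0<K\le\infty$, then
\[
\int|a+\mu c|\,|bw^r|\,dx\le(\lambda_K+\ep)\int(|w|^2+\mu b^2)\,dx .
\]
\end{lem}
\begin{proof}
For fixed $r$, the set of $\mu>0$ with $(a+\mu c)^2<4\mu((ac)_++\ep^2)$ is convex. It is nonempty: take $\mu=|a/c|$ if $ac\ne0$, a large $\mu$ if $c=0$, and a small $\mu$ if $a=0$. The condition is open in $r$, and $\mu=1$ works for large $r$. A partition of unity gives $\mu(r)$. By \eqref{hardy},
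\[
\int(ac)_+|w^r|^2\le\min\{\lambda^2\|w^r\|^2,\ C_0^2K^2\|w^z\|^2\}\le\lambda_K^2\|w\|^2 .
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Fix $0\le\phi_0\in C_c^\infty(0,1)$ with integral one. For $S$ large, put $\kappa=1+sS^{-4}$ and define
\[
h_S=S\int_0^1J_1(\kappa r)e^{-\kappa^2t}\phi_0(s)\,ds,\qquad
g_S=S\int_0^1\kappa^{-2}J_1(\kappa r)e^{-\kappa^2t}\phi_0(s)\,ds .
\]
Then
\begin{equation}\label{caloric}
(\partial_t-\Delta)(h_Se_\theta)=0,\qquad(\partial_t+\Delta)(g_Se_\theta)=-2h_Se_\theta .
\end{equation}
The planar Fourier transforms of these fields are smooth and supported in $1\le|\xi|\le1+S^{-4}$. Hence, for $f=h_S$ or $g_S$ and fixed $i,j$,
\begin{equation}\label{col}
\|fe_\theta\|_{W^{j,\infty}}\le C_jSe^{-t},\qquad
\|\langle r\rangle^i\nabla^j(fe_\theta)\|_{L^2(\R^2)}\le S^{C}e^{-t/2}.
\end{equation}
The Bessel functions and their derivatives are $O(\langle r\rangle^{-1/2})$. Thus $a(\kappa r)-a(r)$ and $c(\kappa r)-c(r)$ are $O(S^{-2})$, uniformly in $r$. This gives
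\begin{equation}\label{close}
|a_{h_S}-Se^{-t}a|+|c_{h_S}-Se^{-t}c|+|D(g_S-h_S)|\le CS^{-1}.
\end{equation}

We write $\Theta(t)=S(1-e^{-t})$ and $\tau=S^{-2}$. The next lemma, proved in Appendix \ref{app}, expresses the instability of the column.

\begin{lem}\label{adjoint}
Let $\ep>0$ be small, define $T_0$ by $e^{1-T_0}=\ep$, and let $S$ be large in terms of $\ep$. There is a smooth $\X$-valued solution of $-\partial_t\Phi=\LL\Phi+\B_{h_S}^*\Phi$ on $[\tau,T_0]$, with axial spectrum in $\{|k|\ge1\}$, such that
\[
\|\Phi(t)\|_{H^5}\le C_\ep S^{1/2}e^{-(\lambda-2\ep)\Theta(t)} .
\]
At $x=0$, $t=\tau$, it satisfies $\sigma_\Phi=1$ and $|\nabla\Phi|\le C_1$, where $C_1$ is an absolute constant.
\end{lem}

\subsection{Parameters and the approximate solution}

Let $K_0\ge1$ be a constant depending only on $\nu$, to be specified at the end of Section \ref{s4}. Put
\[
\gamma=\min\{\lambda/100,\ \lambda-\lambda_{2K_0}\}>0 .
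\]
We then choose $\ep$ small in terms of $\gamma$ and $\beta$, and finally $S_0$ large in terms of $\ep$ and $\eta$. Define
\begin{gather*}
S_n=(1+\ep)^nS_0,\qquad N_n=e^{\gamma S_n/\ep},\qquad M_n=N_n/N_{n-1}=e^{\gamma S_{n-1}},\qquad R_n=e^{10S_n},\\
\delta_n=e^{-(\lambda-3\gamma-5\ep)S_n},\qquad Y_n=\tfrac14M_{n+1}^{-3}\delta_{n+1}^2,\qquad A_n=4e^{\ep S_n}Y_n,\\
\tau_n=S_n^{-2},\qquad t_n=\tau_nN_n^{-2}.
\end{gather*}
Fix $\zeta\in C_c^\infty(\R)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Our approximate solution is
\[
\bar U=(0,he_\theta),\qquad h=\sum_{n\ge1}N_n\,\zeta(N_nz/R_n)\,h_{S_n}(N_nr,N_n^2t),
\]
and $H_0=h(\cdot,0)e_\theta$. By \eqref{col}, the $n$th term has $H^\beta$ norm at most $S_n^CN_n^{\beta-\frac12+5\ep/\gamma}$, uniformly in $t$. Therefore
\begin{equation}\label{data}
\|H_0\|_{H^\beta}\le\eta,\qquad \bar U(t)\to(0,H_0)\ \text{ in }L^2\text{ as }t\to0 .
\end{equation}
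If $U$ solves \eqref{mhd}, then $W=U-\bar U$ solves
\begin{equation}\label{W}
\partial_tW=\LL W+\B_hW+\NN(W)+F,\qquad F=\big(-\PP(h^2e_r/r),\ h_{zz}e_\theta\big).
\end{equation}

To pass to \emph{level $n$ units} is to replace each field $f$ by $f_n(x,t)=N_n^{-1}f(x/N_n,t/N_n^2)$. When $n$ is fixed we drop the index. We then write
\[
X\la X'\quad\text{if}\quad X\le e^{C\ep S}X',\ \text{ with $C$ independent of $\ep$ and $n$.}
\]
Any factor $C_\ep S^{C_\ep}$ is $\la1$. Conversely, a fixed negative power of $M$ beats the loss $e^{C\ep S}$. The definitions give
\begin{equation}\label{sizes}
A\la M^{-3}\delta^2,\qquad Ae^{\lambda S}\la\delta,\qquad e^{-S/2}\le\delta\le e^{-96\gamma S}\le M^{-96},\qquad A\ge e^{-2S}.
\end{equation}

In level $n$ units, write $h=h_<+\zeta_Rh_S+h_>$. Here $\zeta_R=\zeta(z/R)$, and $h_<$ and $h_>$ collect the levels $m<n$ and $m>n$. For $t\ge\tau$ and fixed $j$,
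\begin{equation}\label{levels}
\|\nabla^j(h_<e_\theta)\|_\infty\le C_jSM^{-1-j},\qquad \|h_>e_\theta\|_{H^j}\le e^{-S^2},\qquad \|F\|\le e^{-4S}.
\end{equation}
The first bound follows from scaling, and it holds for all $t\ge0$. The second holds because level $m>n$ carries the factor $\exp(-\frac12\tau N_m^2/N_n^2)$, where $N_m/N_n\ge e^{\gamma S_{m-1}}$.

For the third, note that $R_m/N_m$ decreases with $m$. So every level $m\le n$ has length at least $R$, and \emph{each $z$-derivative of such a level gains a factor $R^{-1}$}. In particular $\|h_z\|+\|h_{zz}\|\le S^CR^{-1/2}$. Finally, \eqref{hardy} gives $\|F\|\le2\|h\|_\infty\|h_z\|+\|h_{zz}\|$.

\section{The proof of Theorem \ref{main1} and Theorem \ref{main2}}\label{s3}

Let $\omega_n(x)=|x|(M_n^2+|x|^2)^{-1/2}$, and let $\Phi_n$ be given by Lemma \ref{adjoint} with $S=S_n$. We call $W$ \emph{admissible at level $n$} if $W_n(\tau_n)$ belongs to $\X$ and to every $H^j$, and
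\begin{equation}\label{adm}
\|W_n(\tau_n)\|\le A_n,\qquad\|\omega_nW_n(\tau_n)\|\le M_n^{-1/4}A_n,\qquad\|W_n(\tau_n)\|_\infty\le\delta_n .
\end{equation}
The input and the dissipation at level $n$ are
\[
y_n=\langle W_n(\tau_n),\Phi_n(\tau_n)\rangle,\qquad
\D_n=\int_{\tau_n}^{S_n^2}\big(\nu\|\nabla w_n\|^2+\|\nabla(b_ne_\theta)\|^2\big)\,dt .
\]

\begin{prop}\label{stage}
Let $W$ be admissible at level $n\ge1$. Then \eqref{W} has a smooth solution on $[t_n,t_{n-1}]$. On this interval, $\|W_n\|+\|W_n\|_\infty\le\delta_n^{1/2}$. Moreover:
\begin{enumerate}
\item[(i)] if $y_n\ge Y_n$, then $\D_n>\delta_n^2$;
\item[(ii)] if $\|W_n(\tau_n)\|\le M_n^{-1/4}A_n$, then $\D_n\le M_n^{-1/3}\delta_n^2$;
\item[(iii)] if $n\ge2$ and $\D_n\le\delta_n^2$, then $W$ is admissible at level $n-1$, and
\[
\|W_{n-1}(\tau_{n-1})\|\le\tfrac12A_{n-1}\big(\D_n\delta_n^{-2}+M_n^{-1/3}\big);
\]
\item[(iv)] if $n\ge2$ and $\D_n=\delta_n^2$, then $y_{n-1}\ge Y_{n-1}$.
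\end{enumerate}
\end{prop}

We postpone the proof to Section \ref{s4}.

\begin{proof}[Proof of Theorem \ref{main1}]
\textbf{Step 1.} \emph{Shooting from a fine level.}
Fix $m\ge2$ and a radial $\phi\in C_c^\infty(\R^3)$ of integral one. Put
\[
Z=\big(\PP\partial_z[S_m^3\phi(S_mx)e_z],\ 0\big).
\]
The Fourier transform shows that $\|\langle x\rangle Z\|+\|Z\|_\infty\le S_m^C$. By Lemma \ref{adjoint} and Taylor's formula,
\[
\langle Z,\Phi_m(\tau_m)\rangle=2+O_\ep(S_m^{-1/2})\ge1 .
\]
For $\rho\in[0,1]$, solve \eqref{W} from time $t_m$ with $W_m(\tau_m)=\rho Y_mZ$. All these data are admissible at level $m$.

Consider first $\rho=0$. By (ii), (iii) and downward induction, $W$ is admissible at every level $n\le m$, and
\begin{equation}\label{zero}
\|W_n(\tau_n)\|\le M_n^{-1/4}A_n,\qquad\D_n<\delta_n^2 .
\end{equation}
In particular, $|y_1|<Y_1/2$ for $\rho=0$.

We claim that for $n=m,\dots,1$ there is $\rho_n>0$ with two properties. The solution is admissible at the levels $n,\dots,m$ for every $\rho\in[0,\rho_n]$, and $y_n\ge Y_n$ for $\rho=\rho_n$.

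We may take $\rho_m=1$. Suppose that $\rho_n$ has been found, with $n\ge2$. On $[0,\rho_n]$ the solutions are uniformly bounded up to time $t_{n-1}$, so $\D_n$ is continuous in $\rho$. It is less than $\delta_n^2$ at $\rho=0$ by \eqref{zero}, and greater than $\delta_n^2$ at $\rho_n$ by (i). Let $\rho_{n-1}$ be the first value at which $\D_n=\delta_n^2$. Then (iii) and (iv) give the claim for $n-1$.

Given $\vartheta\in[\frac12,1]$, the intermediate value theorem now provides $\rho\in[0,\rho_1]$ with
\begin{equation}\label{target}
y_1=\vartheta Y_1 .
\end{equation}
Denote the corresponding solution of \eqref{mhd} by $U^m_\vartheta=\bar U+W$.

\textbf{Step 2.} \emph{Bounds independent of $m$.}
The velocity of $U^m_\vartheta$ is $w$. Let $t\in[t_n,t_{n-1}]$ with $n\le m$, so that $N_n^2t\le M_n^2$. Proposition \ref{stage} gives, for $3\le p\le\infty$,
\begin{equation}\label{phys}
\|W(t)\|\le N_n^{-1/2},\qquad
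t^{\frac12(1-\frac3p)}\|v(t)\|_{L^p}\le M_n\delta_n^{1/2}\le\delta_n^{1/4}.
\end{equation}
By \eqref{sizes}, $\delta_n^{1/8}\le N_n^{-12\ep}\le t_n^{\ep}$. Thus \eqref{vbound} holds on $[t_m,t_0]$ with $\alpha=\ep$, as soon as $\delta_1^{1/8}\le\eta$.

Now use level $1$ units, in which $t_0$ becomes $T=M_1^2\tau_0$. At this time all columns have decayed, by \eqref{col} and \eqref{levels}. So the full solution has norm at most $2\delta_1^{1/2}$ in $L^2\cap L^\infty$. Kato's small-data argument \cite{Kato} applies unchanged to \eqref{mhd}. It shows that the solution is global, and that its $L^p$ norm is at most
\[
C\delta_1^{1/2}(1+t-T)^{-\frac34+\frac3{2p}},\qquad t\ge T,\quad 2\le p\le\infty .
\]
Since $t\le T(1+t-T)$, this is bounded by $\delta_1^{1/4}t^{-\frac12(1-\frac3p)-\frac14}$. Returning to the original units, we obtain \eqref{vbound} for $t\ge t_0$.

\textbf{Step 3.} \emph{Passage to the limit.}
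For fixed $\vartheta$, the $U^m_\vartheta$ are bounded in $L^2\cap L^\infty$ away from $t=0$. By parabolic regularity they are bounded in every $H^j$ on compact subintervals of $(0,\infty)$. A subsequence converges, locally smoothly and weakly in $L^2$ at each time, to a smooth solution $U_\vartheta$.

The limit inherits \eqref{vbound}, \eqref{target} and \eqref{phys}. It satisfies the energy equality between any two positive times. By \eqref{data} and \eqref{phys}, $U_\vartheta(t)\to(0,H_0)$ in $L^2$ as $t\to0$. So the energy equality holds from time zero, and $U_\vartheta$ is a Leray--Hopf solution with the required data.

By \eqref{target}, the $U_\vartheta$ are distinct. Suppose two of them had the same velocity $v$. The difference $B$ of their magnetic fields would satisfy $\frac d{dt}\|B\|^2\le C\|v\|_\infty^2\|B\|^2$ and $B(0)=0$. Since $v\in L^2_tL^\infty_x$, this forces $B=0$, a contradiction. The last assertions of the theorem follow directly from \eqref{vbound}.
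\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Run the construction with a sufficiently small $\eta$. For large $m$, take $U^m=U^m_1(\cdot+t_m)$ and $\widetilde U^m=U^m_{1/2}(\cdot+t_m)$. Their data tend to $(0,H_0)$, by \eqref{data} and \eqref{phys}. The bounds on the velocities were proved in Step 2. By \eqref{target}, the distance between the two solutions at time $t_1-t_m$ is at least $N_1^{-1/2}Y_1/(2\|\Phi_1(\tau_1)\|)$.
\end{proof}

\section{The passage from one column to the next}\label{s4}

In this section $n$ is fixed and $W$ is admissible at level $n$. We work in level $n$ units. A prime marks the quantities of level $n-1$, so that $W'(x,t)=MW(Mx,M^2t)$. We put
\[
T_1=S^2,\qquad T_2=M^2\tau' .
\]
The interval $[t_n,t_{n-1}]$ becomes $[\tau,T_2]$.

\subsection{Upper bounds for the perturbation}

\begin{lem}\label{linear}
Let $0<K\le\infty$ and $t\le T_1$. Suppose that $Z$ is smooth and $\X$-valued, has axial spectrum in $[-K,K]$, and solves $\partial_tZ=\LL Z+\B_hZ+\PP\dv f_1+f_0$ on $[\tau,t]$. Then
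\[
\|Z(t)\|\la e^{\lambda_K\Theta(t)}\|Z(\tau)\|+\sup_{\tau\le s\le t}e^{\lambda_K(\Theta(t)-\Theta(s))}\big(\|f_0(s)\|+\|f_1(s)\|\big).
\]
\end{lem}
\begin{proof}
Write $Z=(w,be_\theta)$ and $E=\int|w|^2+\mu b^2$. By \eqref{B}, \eqref{close} and \eqref{levels}, the contribution of $\B_h$ to $\frac12\frac{dE}{dt}$ is
\[
-Se^{-t}\int\zeta_R(a+\mu c)\,bw^r+O_\ep(E).
\]
The derivatives of $\mu$ produce further terms $O_\ep(E)$, and $f_1$ is absorbed by the dissipation. Lemma \ref{weight} gives
\[
\tfrac12\tfrac{dE}{dt}\le\big((\lambda_K+\ep)Se^{-t}+C_\ep\big)E+C_\ep\big(\|f_0\|^2+\|f_1\|^2\big).
\]
We use this up to time $\log S$, at a loss of $S^{C_\ep}e^{\ep S}$. On $[\log S,T_1]$ the operator norm of $\B_h$ has bounded integral. There the unweighted energy estimate loses only a power of $T_1$.
\end{proof}

\begin{lem}\label{upper}
The solution exists on $[\tau,T_2]$, and $\|W\|+\|W\|_\infty\la\delta$ there. For $\tau\le t\le T_1$,
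\begin{align}
\|W(t)\|&\la\big(\|W(\tau)\|+e^{-4S}\big)e^{\lambda\Theta(t)},\label{u1}\\
\|\omega W(t)\|&\la M^{-1/4}Ae^{\lambda\Theta(t)},\label{u2}\\
\|P_\ep W(t)\|&\la\delta^2,\qquad\|P_{2K_0}W(t)\|\la M^{-1}\delta .\label{u3}
\end{align}
In addition, $\|W(t)\|\la\delta^2$ on $[T_1,T_2]$, and $\|W(T_2)\|_\infty\la\delta^2$.
\end{lem}
\begin{proof}
\textbf{Step 1.} \emph{Existence.}
We argue on the maximal interval on which $\|W\|_\infty\le M^{-2}$. Write $\NN(W)=\PP\dv f_1$, where $|f_1|\le C|W|^2$. Apply Lemma \ref{linear} with $K=\infty$. The term $\|f_1\|\le CM^{-2}\|W\|$ can be absorbed, and we get \eqref{u1}.

On $[T_1,T_2]$, the norm of $\B_h$ has integral at most one, by \eqref{col} and \eqref{levels}. The energy inequality therefore gives
\begin{equation}\label{late}
\|W(t)\|\le C\|W(T_1)\|+CM^2e^{-4S}.
\end{equation}
By \eqref{sizes}, $\|W\|\la\delta$ throughout.

Next, $\B_hW+\NN(W)$ is $\PP\dv$ of a tensor bounded by $CS|W|$. The operator $e^{t\LL}\PP\dv$ has norm $O(t^{-1/2})$ on $L^\infty$, and $e^{t\LL}$ has norm $O(t^{-3/4})$ from $L^2$ to $L^\infty$. Duhamel's formula gives, for $0<t-s\le S^{-3}$,
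\begin{equation}\label{smooth}
\|W(t)\|_\infty\le C\min\big\{\|W(s)\|_\infty,\ (t-s)^{-3/4}\|W(s)\|\big\}+Ce^{-4S}.
\end{equation}
With \eqref{adm}, this yields $\|W\|_\infty\la\delta$, which is much smaller than $M^{-2}$. The bootstrap closes. For later use, note that
\begin{equation}\label{f1}
\|f_1(t)\|\la\delta Ae^{\lambda\Theta(t)}\la\delta^2\qquad(\tau\le t\le T_1).
\end{equation}

\textbf{Step 2.} \emph{Localization in space.}
Repeat the proof of Lemma \ref{linear} with $E=\int\omega^2(|w|^2+\mu b^2)$, using the pointwise bound in Lemma \ref{weight}. We have $|\nabla\omega|\le M^{-1}$ and $|\Delta\omega^2|\le CM^{-2}$.

The only new term comes from the pressure $\pi$ associated with $\B_hW+\NN(W)$. It is a double Riesz transform of the tensor in Step 1, so $\|\pi\|\le CS\|W\|$. Hence
\[
\Big|\int\pi\,w\cdot\nabla\omega^2\Big|\le CSM^{-1}\|W\|\,\|\omega W\| .
\]
We obtain the estimate of Lemma \ref{linear} for $\|\omega W\|$, with source
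\[
SM^{-1}\|W\|+\|f_1\|+\|F\|\la M^{-1}Ae^{\lambda\Theta(t)} .
\]
Together with \eqref{adm}, this proves \eqref{u2}.

\textbf{Step 3.} \emph{Low axial frequencies.}
The coefficients of $\B_h$ have $z$-derivatives of size $O(S/R)$. Hence $\|[P_K,\B_h]\|\le CS/(KR)$. For $K\ge\ep$, the function $P_KW$ thus satisfies the hypotheses of Lemma \ref{linear}, with sources $P_Kf_1$ and $\|f_0\|\le2e^{-4S}$. By \eqref{f1},
\[
\|P_KW(t)\|\la Ae^{\lambda_KS}+\delta^2 .
\]
Since $\lambda_\ep\le C_0\ep$ and $\lambda_{2K_0}\le\lambda-\gamma$, \eqref{u3} follows from \eqref{sizes}.

\textbf{Step 4.} \emph{Decay.}
The function $Z=(1-P_\ep)W$ solves the same kind of equation, and $\|\nabla Z\|\ge\frac\ep2\|Z\|$. On $[T_1/2,T_1]$, the norm of $\B_h$ is $O(SM^{-2})$. The energy inequality gives
\[
\|Z(T_1)\|\le e^{-S^2/C_\ep}\|Z(T_1/2)\|+C_\ep\sup\big(\|f_0\|+\|f_1\|\big)\la\delta^2 .
\]
So $\|W(T_1)\|\la\delta^2$ by \eqref{u3}. The remaining claims follow from \eqref{late} and \eqref{smooth}.
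\end{proof}

We record two consequences. Since $\|W\|^2\le\|P_{2K_0}W\|^2+K_0^{-2}\|\partial_zW\|^2$, the bound \eqref{u3} gives
\begin{equation}\label{poincare}
\int_\tau^{T_1}\|W\|^2\,dt\le CK_0^{-2}\D+M^{-1}\delta^2 .
\end{equation}
Also, the unweighted energy identity for \eqref{W} reads
\begin{equation}\label{ident}
\tfrac12\tfrac d{dt}\|W\|^2+\nu\|\nabla w\|^2+\|\nabla(be_\theta)\|^2=-\int(Dh\,bw^r+h_zbw^z)\,dx+\langle F,W\rangle .
\end{equation}
We integrate it, using \eqref{levels} and $\|W(\tau)\|+\|W(T_1)\|\la\delta^2$. The result is
\begin{equation}\label{diss}
-\int_\tau^{T_1}\!\!\int\zeta_R\,Dh_S\,bw^r\,dx\,dt=\D+O(M^{-1}\delta^2).
\end{equation}

\subsection{The corrector function and the transfer identity}

Assume $n\ge2$, and let $h'$ be $h_<$ expressed in level $n-1$ units. Given $\Psi_*\in\X$, solve
\[
-\partial_s\Psi=\LL\Psi+\B_{h'}^*\Psi\quad\text{on }[0,\tau'],\qquad\Psi(\tau')=\Psi_* .
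\]
The coefficients and their derivatives are $O(S)$, and $S\tau'\le1$. The weight $\langle x\rangle^{-2}$ belongs to the Muckenhoupt class $A_2$, so $\PP$ is bounded on the corresponding weighted $L^2$ space \cite[Chapter V]{Stein}. The heat semigroup has its usual smoothing bounds on that space for times at most one. Duhamel's formula therefore yields
\begin{equation}\label{back}
\|\langle x\rangle^{-i}\nabla^j\Psi(s)\|\le C_j(\tau'-s)^{-j/2}\|\langle x\rangle^{-i}\Psi_*\|,\qquad i=0,1 .
\end{equation}
Define
\[
\sigma(x,t)=\sigma_\Psi(x/M,t/M^2),\qquad G(x,t)=|\nabla\Psi|(x/M,t/M^2).
\]
If $t\le T_1$, then $s=t/M^2\le\tau'/2$. At such times, each fixed Sobolev norm of $\Psi$ and of $\partial_s\Psi$ is at most $S^C\|\Psi_*\|$.

\begin{lem}\label{transfer}
We have
\[
M^3\langle W'(\tau'),\Psi_*\rangle=\int_\tau^{T_1}\!\!\int\big(Q-\sigma\,\zeta_R\,Dh_S\,bw^r\big)\,dx\,dt+\mathcal E,
\]
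where $|Q|\le C(G+|\sigma|)|W|^2$ with $C$ absolute, and $|\mathcal E|\la M^{-1/2}\delta^2\|\Psi_*\|$.
\end{lem}
\begin{proof}
Let $\|\Psi_*\|=1$, and set $\widetilde\Psi(x,t)=M\Psi(x/M,t/M^2)=(\varphi,\chi e_\theta)$. Then
\[
(\partial_t+\LL+\B^*_{h_<})\widetilde\Psi=0,\qquad\varphi^r=r\sigma,\qquad|\nabla\widetilde\Psi|=G,\qquad\|\widetilde\Psi\|\le CM^{5/2}.
\]
The quantity to be computed is $\langle W(T_2),\widetilde\Psi(T_2)\rangle$.

\textbf{Step 1.} \emph{Late times.}
On $[T_1,T_2]$ we have
\[
\tfrac d{dt}\langle W,\widetilde\Psi\rangle=\langle\B_{h-h_<}W+\NN(W)+F,\widetilde\Psi\rangle .
\]
Here $\|\B_{h-h_<}\|\le e^{-S^2/2}$ and $\|W\|\,\|W\|_\infty\la\delta^3$. By \eqref{back}, $\int\|\nabla\widetilde\Psi\|\,dt\le CM^{7/2}$. So the total change on this interval is
\[
\la M^{9/2}e^{-4S}+M^{7/2}\delta^3\la M^{-1}\delta^2 .
\]

\textbf{Step 2.} \emph{The corrector.}
On $[\tau,T_1]$ the column acts on $\widetilde\Psi$. By \eqref{B}, the magnetic component of $\B^*_{\zeta_Rh_S}\widetilde\Psi$ is $-2\zeta_R\sigma h_Se_\theta$. To cancel it, we introduce
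\[
\Xi=(0,\xi e_\theta),\qquad\xi=-\zeta_R\,\sigma\,g_S .
\]
Let $\tilde h=h-h_>$, and consider the residual
\[
\mathcal R=(\partial_t+\LL+\B^*_{\tilde h})(\widetilde\Psi+\Xi).
\]
By \eqref{caloric}, its magnetic component is
\[
-g_Se_\theta\,(\partial_t+\Delta)(\zeta_R\sigma)-2\nabla(\zeta_R\sigma)\cdot\nabla(g_Se_\theta).
\]
Its velocity component is
\[
-\PP\Big[\big(\chi\zeta_Rc_{h_S}+\xi c_{\tilde h}\big)e_r+\big(\chi\,\partial_z(\zeta_Rh_S)+\xi\,\tilde h_z\big)e_z\Big].
\]
Apply the second inequality of \eqref{hardy} to the $e_r$ part. Then every term contains a factor built from $h_S$ or $g_S$, which is localized in $r$ by \eqref{col}. Every term also has a derivative on a slowly varying factor.

Indeed, by \eqref{sigma} and \eqref{back}, a derivative of order $i$ of $\sigma$ or $\chi/r$ has $L^2_zL^\infty_{x_h}$ norm at most $S^CM^{1/2-i}$. A time derivative counts twice. A $z$-derivative of $\zeta_R$ or of $\tilde h$ gains $R^{-1}\le M^{-1}$. Consequently, for fixed $j$,
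\[
\|\partial_z^j\mathcal R\|\le S^{C_j}M^{-1/2-j}.
\]
Choose $j\ge1/\gamma$, so that $M^{-j}\la\delta$. By \eqref{u3},
\[
|\langle W,\mathcal R\rangle|\le\|P_\ep W\|\,\|\mathcal R\|+(2/\ep)^j\|W\|\,\|\partial_z^j\mathcal R\|\la M^{-1/2}\delta^2 .
\]

\textbf{Step 3.} \emph{The quadratic terms.}
We integrate over $[\tau,T_1]$ the identity
\[
\tfrac d{dt}\langle W,\widetilde\Psi+\Xi\rangle=\langle W,\mathcal R\rangle+\langle\B_{h_>}W+F+\NN(W),\ \widetilde\Psi+\Xi\rangle .
\]
The boundary term at $\tau$ is $\la AM^{5/2}\la M^{-1/2}\delta^2$. The terms containing $\Xi(T_1)$, $h_>$ or $F$ are smaller, by \eqref{col} and \eqref{levels}. By \eqref{tri}, the integrand of $\langle\NN(W),\widetilde\Psi\rangle$ is $O(G|W|^2)$, and
\[
\langle\NN(W),\Xi\rangle=-\int\sigma\,\zeta_R\,Dg_S\,bw^r\,dx-\int g_S\,b\,w\cdot\nabla(\zeta_R\sigma)\,dx .
\]
The last integral is $\la M^{-1}\delta^2$. By \eqref{close}, we may replace $Dg_S$ by $Dh_S$ and include the difference in $Q$.
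\end{proof}

\subsection{The proof of Proposition \ref{stage}}

Existence and the bound by $\delta^{1/2}$ are contained in Lemma \ref{upper}.

\textbf{Step 1.} \emph{Amplification: proof of (i).}
On $[\tau,T_0]$,
\[
\tfrac d{dt}\langle W,\Phi\rangle=\langle(\B_h-\B_{h_S})W+\NN(W)+F,\ \Phi\rangle .
\]
Where $\zeta_R\ne1$ we have $\omega\ge\frac12$. Hence
\[
\|(\B_h-\B_{h_S})W\|\le CS\|\omega W\|+CSM^{-2}\|W\| .
\]
By Lemma \ref{adjoint}, \eqref{u1}, \eqref{u2} and \eqref{f1}, the derivative of $\langle W,\Phi\rangle$ is $\la M^{-1/4}A\la M^{-1/4}Y$. So $\langle W,\Phi\rangle\ge Y/2$ on $[\tau,T_0]$.

On $[T_0-1,T_0]$ we have $\Theta\ge(1-\ep)S$. The axial spectrum of $\Phi$ lies in $\{|k|\ge1\}$, so on this interval
\[
\|\partial_zW\|\ge\frac{Y}{2\|\Phi\|}\ge e^{(\lambda-3\ep)S}Y\ge\tfrac14e^{\ep S}\delta .
\]
The last inequality follows from the definitions of $Y$ and $\delta$, and from $\lambda\le\frac12$. Hence $\D>\delta^2$.

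\textbf{Step 2.} \emph{Small inputs: proof of (ii).}
By \eqref{u1} and \eqref{sizes}, $\|W\|\la M^{-1/4}\delta$ on $[\tau,T_1]$. Then \eqref{ident} gives $\D\la M^{-1/2}\delta^2$, which implies (ii).

\textbf{Step 3.} \emph{Admissibility at the next level: proof of (iii).}
For $t\le T_1$ we have $G+|\sigma|\le S^C\|\Psi_*\|$. Lemma \ref{transfer}, \eqref{poincare} and duality give
\[
M^3\|W'(\tau')\|\le S^C\big(\D+M^{-1/3}\delta^2\big).
\]
Since $A'=e^{\ep S'}M^{-3}\delta^2$, this proves the inequality in (iii) and the first condition in \eqref{adm}. The third condition holds because $\|W'(\tau')\|_\infty\la M\delta^2$.

For the second condition, we may assume $W'(\tau')\ne0$. Take
\[
\Psi_*=\frac{\PP\big((\omega')^2W'(\tau')\big)}{\|\omega'W'(\tau')\|}.
\]
Then $\|\Psi_*\|\le1$. Since $\omega'\le|x|/M'$, we also have $\|\langle x\rangle^{-1}\Psi_*\|\le C/M'$. By \eqref{back} with $i=1$, it follows that $G+|\sigma|\le S^C/M'$ for $|x|\le M$. For $|x|\ge M$ we have $\omega^2\ge\frac12$. Lemma \ref{transfer} and \eqref{u2} now yield
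\[
M^3\|\omega'W'(\tau')\|\la\int_\tau^{T_1}\Big(\frac{\|W\|^2}{M'}+\|\omega W\|^2\Big)dt+M^{-1/2}\delta^2\la M^{-1/2}\delta^2 .
\]
Thus $\|\omega'W'(\tau')\|\le(M')^{-1/4}A'$.

\textbf{Step 4.} \emph{Positivity of the output: proof of (iv).}
Take $\Psi_*=\Phi'(\tau')$, where $\Phi'=\Phi_{n-1}$. By Lemma \ref{adjoint} and the equation for $\Psi$,
\[
\|\Psi(0)-\Psi_*\|_{H^3}\le CS\tau'\|\Psi_*\|_{H^5}\le C_\ep S^{-1/2}.
\]
Hence $\frac34\le\sigma(0,0)\le2$ and $G(0,0)\le C_1+1$. For $t\le T_1$,
\[
|\sigma(x,t)-\sigma(0,0)|+|G(x,t)-G(0,0)|\la\omega(x)+M^{-1}.
\]
By \eqref{u2}, freezing $\sigma$ and $G$ at $(0,0)$ in Lemma \ref{transfer} causes an error $\la M^{-1/4}\delta^2$. We apply \eqref{diss} to the main term and \eqref{poincare} to $Q$. This gives
\[
M^3y'\ge\tfrac34\D-C_2K_0^{-2}\D-M^{-1/5}\delta^2 ,
\]
where $C_2$ depends only on $\nu$ and on the absolute constant $C_1$.

We fix $K_0\ge1$ with $K_0^2\ge4C_2$. This choice does not involve $\gamma$, $\ep$ or $S_0$. If $\D=\delta^2$, then $y'\ge\frac14M^{-3}\delta^2=Y'$. The proposition is proved.\qed

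\appendix
\section{Proof of Lemma \ref{adjoint}}\label{app}

We identify a function $u(r)$ with the planar field $ue_r$, and use the Sobolev norms of that field on $\R^2$. The operator $\mathcal A=-\partial_rD$ is then minus the Laplacian. Put $\mathcal G_k=(1+k^{-2}\mathcal A)^{-1}$. For
\[
\Phi_k=\big(u\cos kz\,e_r-k^{-1}Du\,\sin kz\,e_z,\ f\cos kz\,e_\theta\big),
\]
the adjoint equation becomes
\begin{equation}\label{mode}
-\partial_tu+\nu(\mathcal A+k^2)u=-\mathcal G_k(c_{h_S}f),\qquad
-\partial_tf+(\mathcal A+k^2)f=-a_{h_S}u .
\end{equation}

\textbf{Step 1.} \emph{The ideal operator.}
Give $H^1$ the squared norm $\int(u^2+k^{-2}|Du|^2)\,r\,dr$. The operator $u\mapsto\mathcal G_k(ac\,u)$ is self-adjoint on this space. It is compact, because $ac\to0$ at infinity. Its largest eigenvalue is
\[
\varrho^2=\max_u\frac{\int ac\,u^2\,r\,dr}{\int(u^2+k^{-2}|Du|^2)\,r\,dr},
\]
which tends to $\lambda^2$ as $k\to\infty$. Fix $k=k_*\ge1$ such that $\varrho\ge\lambda-\ep$.

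An eigenfunction solves $\varrho^2(u+k_*^{-2}\mathcal Au)=ac\,u$. This equation has a regular singular point at $r=0$, with exponents $\pm1$. The eigenvalue is therefore simple, and its eigenfunction $u_*$ can be normalized by $\partial_ru_*(0)=1$. By elliptic regularity, $u_*$ lies in every $H^j$.

On $\mathcal Y=H^1\times L^2$, consider the compact operator
\[
\mathcal T(u,f)=-\big(\mathcal G_{k_*}(cf),\ au\big).
\]
The first component of $\mathcal T^2(u,f)$ is $\mathcal G_{k_*}(ac\,u)$. Hence every nonzero eigenvalue of $\mathcal T$ is real or purely imaginary, and $\varrho$ has strictly the largest real part. Its eigenspace is spanned by $V_*=(u_*,-au_*/\varrho)$. There is no Jordan block, since one would produce a Jordan block for $\mathcal G_{k_*}ac$. Thus
\begin{equation}\label{proj}
e^{-\varrho L}e^{L\mathcal T}\to\Pi_*\quad\text{in operator norm as }L\to\infty,
\end{equation}
where $\Pi_*V=\ell(V)V_*$ is the spectral projection.

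\textbf{Step 2.} \emph{An invariant cone.}
Let $k\in[k_*,k_*+S^{-1}]$. Let $V=(u,f)$ solve \eqref{mode} backward from $V(T_0)=V_*$. By \eqref{close}, the right side of \eqref{mode} is $(Se^{-t}\mathcal T+O_\ep(1))V$, where the error is a bounded operator on $\mathcal Y$.

Let $\varsigma>0$ be small. By \eqref{proj}, choose $L_0\ge1$ such that
\[
\|e^{-\varrho L}e^{L\mathcal T}-\Pi_*\|+3e^{-\varrho L}\le\varsigma\qquad(L\ge L_0).
\]
Divide $[\tau,T_0]$ into steps, on each of which $\Theta$ increases by an amount in $[L_0,2L_0]$. Each step has length $O_\ep(L_0/S)$.

Consider a subinterval of a step on which $\Theta$ increases by $L$. We claim that, for large $S$, the backward propagator over it differs from $e^{L\mathcal T}$ by at most $3$ in norm. To see this, expand the propagator in its Dyson series around the diffusion semigroup. That semigroup consists of self-adjoint contractions, and over a step it tends strongly to the identity as $S\to\infty$. Since $\mathcal T$ is compact, each term of positive order converges in norm to the corresponding term of the exponential series. The convergence is uniform, and the series is uniformly dominated. The terms of order zero differ by at most $2$. This proves the claim.

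The propagator over a full step is therefore $e^{\varrho L}(\Pi_*+O(\varsigma))$. Suppose that, at the right end of the step,
\[
V=\ell(V)(V_*+V^\perp),\qquad\ell(V)>0,\qquad\|V^\perp\|\le\|V_*\| .
\]
Then $V$ has the same form at the left end, with $\|V^\perp\|=O_\ep(\varsigma)$. The coefficient $\ell(V)$ is multiplied by $e^{\varrho L}(1+O_\ep(\varsigma))$, which is at least $e^{(\varrho-\ep)L}$ for small $\varsigma$.

For a time $t$ in a step with left end $\underline t$, the claim also gives
\[
\|V(t)\|\le C_\ep\,\ell(V(\underline t))\,e^{-\varrho(\Theta(t)-\Theta(\underline t))}.
\]
Put $\ell_0=\ell(V(\tau))$ and note that $\Theta(\tau)\le1$. By induction over the steps,
\begin{equation}\label{cone}
\|V(t)\|_{\mathcal Y}\le C_\ep\ell_0e^{-(\varrho-\ep)\Theta(t)},\qquad
\|\ell_0^{-1}V(\tau)-V_*\|_{\mathcal Y}\le C_\ep\varsigma .
\end{equation}
The constant $C_\ep$ does not depend on $\varsigma$.

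\textbf{Step 3.} \emph{The values on the axis.}
Let $X_j=\|u\|_{H^{j+1}}+\|f\|_{H^j}$. The operator $\mathcal G_k$ gains two derivatives. So \eqref{col} and Duhamel's formula give
\[
X_j(t)\le CX_j(T_0)+C_{j,\ep}\int_t^{T_0}X_{j-1}(s)\,d\Theta(s),\qquad j\ge1 .
\]
By induction, the first bound in \eqref{cone} holds for every $X_j$, with constants independent of $\varsigma$. Interpolating with the second bound, we see that $\ell_0^{-1}V(\tau)$ is as close as we wish to $V_*$ in $C^1$, if $\varsigma$ is small.

The components of $V_*$ have radial derivatives $1$ and $-1/\varrho$ at $r=0$. We may therefore fix $\varsigma=\varsigma(\ep)$ so that
\[
d_k:=\partial_ru(0,\tau)\in[\ell_0/2,\,2\ell_0],\qquad|\partial_rf(0,\tau)|\le4d_k/\lambda .
\]
Finally, set
\[
\Phi=S\int_{k_*}^{k_*+1/S}d_k^{-1}\Phi_k\,dk .
\]
Plancherel's theorem and $\varrho\ge\lambda-\ep$ give the required $H^5$ bound. At $x=0$, $t=\tau$, we have $\sigma_\Phi=1$ and $|\chi/r|\le4/\lambda$. So $|\nabla\Phi|$ is bounded there by an absolute constant.\qed

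\end{document}
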